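\documentclass[12pt]{amsart}

\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}[lem]{Definition}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{rema}[lem]{Remark}
\newtheorem{theo}[lem]{Theorem}
\newtheorem{coro}[lem]{Corollary}

\begin{document}
\parindent0em
\parskip0.2cm
\title{Convex sets and closed geodesics of linear connections on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We use minimal convex sets to find closed geodesics of an arbitrary linear connection, and more
generally closed paths of a path geometry, on a closed surface of genus at least two. There is no
variational principle, and a free homotopy class need not contain a closed geodesic. We show that
the classes which do are exactly those that can be moved off a certain multicurve. Every multicurve
occurs, and the number of closed geodesics always grows at least exponentially with the length.
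\end{abstract}
\maketitle

\section{Introduction}
Let $M$ be a closed connected oriented surface with a Riemannian metric. A \emph{path geometry} on
$M$ is given by a smooth function $\lambda$ on the unit tangent bundle with
\[\lambda(x,-w)=-\lambda(x,w).\]
Its \emph{paths} are the unit speed curves $\gamma$ with geodesic curvature
$\lambda(\gamma,\gamma')$. The condition on $\lambda$ says that a path run backwards is again a
path. The metric is only an auxiliary device: with another metric the same unparametrized curves
are described by another such function. A \emph{closed path} is a periodic one, run through any
number of periods.

The main example comes from a linear connection $\nabla$. Write $\nabla=\nabla^0+A$, where
$\nabla^0$ is the Levi-Civita connection, and let $J$ be rotation by a right angle. The
unparametrized geodesics of $\nabla$ are the paths of $\lambda(x,w)=-\langle A(w,w),Jw\rangle$. We
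call a geodesic of $\nabla$ closed if it is closed as a path. This covers projective structures,
Weyl structures and Gaussian thermostats.

If $\nabla=\nabla^0$, every nontrivial free homotopy class contains a closed geodesic, namely a
shortest loop. For a general connection there is nothing to minimize, and on the torus there are
connections without any closed geodesic. So suppose that the genus is at least two. Must a closed
geodesic exist, and which classes contain one?

By a \emph{multicurve} we mean a finite, possibly empty, union of disjoint simple closed curves
which are essential and pairwise nonisotopic. Our answer is that all obstructions are recorded by
one multicurve.

\begin{theo}\label{itheo}
Let $M$ be a closed connected oriented surface of genus at least two with a path geometry.
\begin{enumerate}
\item There is a multicurve $\sigma$, unique up to isotopy, such that a nontrivial free homotopy
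class contains a closed path if and only if it contains a loop disjoint from $\sigma$.
\item There is a $c>0$ such that for all large $T$ at least $e^{cT}$ free homotopy classes contain
a closed path of length at most $T$.
\end{enumerate}
Every multicurve in $M$ arises in this way from some linear connection.
\end{theo}

Passing to the orientation cover if necessary, we get

\begin{coro}
Every linear connection on a closed surface of negative Euler characteristic has infinitely many
geometrically distinct closed geodesics.
\end{coro}

Part (1) extends the existence theorem for Riemannian surfaces, which goes back to Hadamard
\cite{hadama}. Part (2) extends the exponential growth of closed Riemannian geodesics, for which see
Katok \cite{katok}. Outside the variational setting, closed geodesics were available when the flow
is Anosov, since Ghys \cite{ghys} showed that it is then orbit equivalent to a hyperbolic geodesic
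flow. Wojtkowski \cite{wojtko} gives a curvature condition under which a Gaussian thermostat is
Anosov. We know of no earlier result that gives even one closed geodesic for an arbitrary
connection on such a surface. Deforming the connection to a Riemannian one and using the index of
Fuller \cite{fuller} does not work, since whole homotopy classes can lose their closed geodesics on
the way; see Section \ref{examp}.

The existence problem has also been studied for other kinds of connections. Boulanger, Ghazouani and
Tahar \cite{bogota} prove existence on dilation surfaces and ask which affine structures carry a
closed geodesic. These are flat connections with singularities, to which our theorem does not apply.
Allout, Belkacem and Zeghib \cite{albeze} construct compact Lorentz manifolds without closed
geodesics.

The proof replaces short curves by small convex sets. We show that a convex set which is minimal
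among those carrying the fundamental group is bounded by closed paths. For annuli in variational
problems a criterion of this kind is due to Whittaker \cite{whitta} and Birkhoff \cite{birkho}. Our
argument is instead modelled on the Krein--Milman theorem. To get convex sets we cut the surface
along paths, prolonging each cut until it runs into an earlier one. This device is familiar from
convex partitions of polygons and from the motorcycle graphs of Eppstein and Erickson
\cite{epperi}. Each cut changes the topology by a bounded amount, so on a surface of large genus
some stage leaves a convex piece with an essential boundary curve. A theorem of Scott \cite{scott}
lets us move between subgroups and finite covers.

\section{Review of path geometries and hyperbolic surfaces}\label{review}
Let $S$ be an oriented Riemannian surface without boundary with a path geometry. We use the word
path only for paths of this geometry, and call a compact piece of a path a \emph{segment}. Exactly
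one maximal path is tangent to a given tangent line. Hence two paths through a point either cross
transversely there or agree near it. We write $B(p,r)$ for the closed metric disc.

The following is Whitehead's theorem on convex neighbourhoods \cite{whiteh}. It holds because on a
small disc, rescaled to unit size, the metric and the equation of the paths are close to the
Euclidean ones.

\begin{lem}\label{white}
For every compact subset of $S$ there is a $\rho>0$ with the following property. Let $p$ be in this
subset and $0<r\leq\rho$. Then $B(p,r)$ is an embedded disc, and any two of its points $x,y$ are
joined by exactly one segment $[x,y]$ in $B(p,\rho)$. This segment depends continuously on $x,y$,
has length at most $2d(x,y)$, and lies in the interior of $B(p,r)$ except possibly for its ends.
Every path through an interior point of $B(p,r)$ reaches the boundary in both directions.
\end{lem}

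A segment in $B(p,r)$ with both ends on the boundary is a \emph{chord}. Two different chords meet at
most once. A chord therefore divides the disc into two closed halves, each of which contains $[x,y]$
whenever it contains $x$ and $y$. The segments starting at a point $x$ give polar coordinates around
$x$.

From now until the end of Section \ref{growth}, $M$ is as in Theorem \ref{itheo} and carries a fixed
hyperbolic metric. The word \emph{geodesic} refers to this metric. We write
$M=G\backslash\mathbb{H}^2$ and lift the path geometry to all covers. One $\rho$ works for all of
them.

For a finitely generated noncyclic subgroup $H\leq G$ let $N=H\backslash\mathbb{H}^2$, and let
$P\subset N$ be the convex core. This is a compact surface with geodesic boundary and $\chi(P)<0$.
Its preimage $\tilde{P}$ is the convex hull of the limit set $\Lambda$ of $H$. The components of
$\partial\mathbb{H}^2-\Lambda$ are the \emph{gaps}, and they correspond to the boundary lines of
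$\tilde{P}$. An element of $H$ is \emph{peripheral} if it is represented by a loop in $\partial P$,
and \emph{primitive} if it is not a proper power.

Finitely many closed geodesics in the interior of $P$ \emph{fill} $P$ if each component of their
complement is a disc or a collar of a boundary curve. We call their lifts to $\tilde{P}$ the
\emph{axes} of the family. Two standard consequences will be used.
\begin{enumerate}
\item[(F1)] The union of the axes is connected.
\item[(F2)] A complete geodesic in $\tilde{P}$ which is not a boundary line crosses an axis
transversely. So does a geodesic arc joining two different boundary lines.
\end{enumerate}
If $\sigma\subset M$ is a geodesic multicurve, the components of $M$ cut open along $\sigma$ are its
\emph{pieces}. Each piece is the convex core of its fundamental group.

\begin{lem}\label{span}
For any set $\mathcal{S}$ of closed geodesics in $M$ there is a geodesic multicurve $\sigma$ such that
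\begin{enumerate}
\item no member of $\mathcal{S}$ crosses $\sigma$;
\item each piece is filled by members of $\mathcal{S}$ or has no member in its interior;
\item each curve of $\sigma$ is a member of $\mathcal{S}$ or a boundary curve of a filled piece.
\end{enumerate}
\end{lem}
\begin{proof}
Take finitely many members with connected union, other than a single simple closed geodesic. They
fill a subsurface, obtained from a regular neighbourhood by adding complementary discs and
straightening the boundary. A member that crosses the boundary of this subsurface crosses one of
the filling geodesics. Adding it gives a subsurface with a larger value of $3h+b$, where $h$ is the
genus and $b$ the number of boundary curves. This number is bounded. So every such subsurface lies
in a maximal one, and no member crosses the boundary of a maximal one.

By (F2) and maximality, different maximal subsurfaces have disjoint interiors. The members not in
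any of these interiors are simple and pairwise disjoint. Let $\sigma$ consist of these members and
the boundaries of the maximal subsurfaces.
\end{proof}

We also need the following form of subgroup separability.

\begin{theo}\cite{scott}\label{lerf}
Let $H\leq G$ be finitely generated and $Q\subset H\backslash\mathbb{H}^2$ compact. Then the covering
$H\backslash\mathbb{H}^2\to M$ factors through a finite cover $M'$ of $M$ into which $Q$ projects
injectively.
\end{theo}

\section{Minimal convex sets}\label{minimal}
In this section $S$ is any connected surface as in Lemma \ref{white} that is not simply connected.
We consider subsets of a fixed compact set, and $0<\varepsilon\leq\rho/2$.

\begin{defi}\em
A closed set $K$ is \emph{$\varepsilon$-convex} if $[x,y]\subset K$ for all $x,y\in K$ with
$d(x,y)<\varepsilon$. A \emph{carrier} is a nonempty compact $\varepsilon$-convex set $K\subset S$
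whose preimage $\tilde{K}$ in the universal cover $\tilde{S}$ is arcwise connected.
\end{defi}

\begin{lem}\label{zorn}
Every carrier contains a minimal carrier.
\end{lem}
\begin{proof}
By Zorn's lemma it suffices to show that the intersection $K$ of a chain of carriers is a carrier.
It is nonempty, compact and $\varepsilon$-convex. Some member $K'$ of the chain lies within distance
$\varepsilon/4$ of $K$. Join two given points of $\tilde{K}$ by a curve in $\tilde{K}'$, and
subdivide it so that consecutive points are at most $\varepsilon/4$ apart. Move each of these points
to a nearest point of $\tilde{K}$. Consecutive points are now less than $\varepsilon$ apart, so they
are joined by segments in $\tilde{K}$.
\end{proof}

\begin{lem}\label{noextr}
Every point $p$ of a minimal carrier $K$ is an interior point of a segment contained in $K$.
\end{lem}
\begin{proof}
Suppose not. Put $B=B(p,\varepsilon/3)$ and $C=K\cap B$, so that $C$ contains $[x,y]$ for all
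$x,y\in C$. The set $C\cap\partial B$ is nonempty, because $\tilde{K}$ connects different lifts of
$p$. Let $\Theta$ be the compact set of initial directions of the segments $[p,x]$ with
$x\in C\cap\partial B$.

We claim that $\Theta$ lies in an open half circle. Otherwise $0$ is a positive combination of two
or three elements of $\Theta$. Two opposite directions are excluded by the assumption on $p$. So let
$x,y,z\in C\cap\partial B$ give three such directions, no two of them opposite. The chord through
$p$ and $x$ separates $y$ from $z$, so it meets $[y,z]$ in a point $q\neq y$. The chord through $p$
and $y$ separates $x$ from $z$, and hence $x$ from $q$. Thus $p$ is an interior point of
$[x,q]\subset C$, a contradiction.

It follows that some chord through $p$ has $C\cap\partial B$ strictly on one side. Moving its ends
slightly towards that side gives a chord $\ell$ which strictly separates $p$ from $C\cap\partial B$.
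Let $E$ be the part of $C$ strictly on the same side of $\ell$ as $p$. Then $E$ is open in $K$, and
its frontier in $K$ lies in the connected set $C\cap\ell$. We show that the nonempty compact set
$K'=K-E$ is a carrier, contrary to minimality.

Suppose $x,y\in K'$, $d(x,y)<\varepsilon$, and $[x,y]$ meets $E$ at $z$. The component of
$[x,y]\cap B$ through $z$ is a segment whose ends lie in $C-E$. These ends, and therefore the whole
segment, lie in the closed half of $B$ that does not contain $p$. This contradicts $z\in E$. So $K'$
is $\varepsilon$-convex. Finally, a curve in $\tilde{K}$ between points of $\tilde{K}'$ meets
finitely many lifts of the closure of $E$. It can be rerouted around each of them along the
corresponding lift of $C\cap\ell$. So $\tilde{K}'$ is arcwise connected.
\end{proof}

\begin{prop}\label{front}
The frontier ${\rm Fr}\,K$ of a minimal carrier $K$ is a finite union of disjoint simple closed
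paths. Every essential simple closed curve disjoint from $K$ is freely homotopic to one of them,
suitably oriented. For $p\in K$ and $B=B(p,\varepsilon/3)$ the length of $B\cap{\rm Fr}\,K$ is at
most twice that of $\partial B$.
\end{prop}
\begin{proof}
Let $x\neq w$ be points of $K\cap B$, with $w$ in the interior of $B$. Polar coordinates around $x$
show that the open segment from $x$ to $w$ lies in the interior of $K$ in each of two cases:
\begin{enumerate}
\item[(a)] $w$ is an interior point of $K$;
\item[(b)] some segment in $K$ has $w$ as an interior point and is transverse to $[x,w]$.
\end{enumerate}
Through a point of ${\rm Fr}\,K$ passes a segment in $K$, by Lemma \ref{noextr}. Near this point it
lies in ${\rm Fr}\,K$, by (a). If $[x,w]\subset{\rm Fr}\,K$, then by (b) the segment through $w$
given by Lemma \ref{noextr} continues $[x,w]$. Hence ${\rm Fr}\,K$ is a union of complete paths, and
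by (b) no segment in $K$ crosses any of them.

So ${\rm Fr}\,K$ meets the interior of $B$ in disjoint chords, and $K\cap B$ lies on one side of
each. On their other sides these chords cut off nonoverlapping arcs of $\partial B$. Each chord is at
most twice as long as its arc, which gives the length estimate. In particular only finitely many of
the chords meet $B(p,\varepsilon/6)$. Thus ${\rm Fr}\,K$ is a compact $1$-manifold, and its components
are simple closed paths.

Let $b$ be an essential simple closed curve in $S-K$, and let $V$ be the component of
$\tilde{S}-\tilde{K}$ containing a lift of $b$. The frontier of $V$ is a nonempty union of lifts of
these closed paths, and each lift separates $\tilde{S}$. Suppose there were two of them. A curve in
$\tilde{K}$ from the first to the second would have to leave the first on the side of $V$, which is
impossible. So there is only one, and the stabilizer of $V$ preserves it. Hence $b$ is homotopic to a
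multiple of one of the closed paths. An essential simple closed curve in an oriented surface is not a
proper power, so the multiple is $\pm1$.
\end{proof}

\section{Nets and their faces}\label{nets}
In this section $S$ is a cover of $M$.

\begin{defi}\em
A \emph{net} in $S$ is a locally finite union $\mathcal{N}$ of segments. It is a graph, and it cuts a
small disc around each of its points into finitely many sectors. A sector is \emph{reflex} if its
angle exceeds $\pi$, and its vertex is then a \emph{reflex point}. A \emph{face} is a component of
$S-\mathcal{N}$. It is \emph{convex} if it is relatively compact and contains no reflex sector.
\end{defi}

A free end of an edge is a reflex point. An interior point of a segment in $\mathcal{N}$ is not.
Adding segments to $\mathcal{N}$ cannot turn a nonreflex point of $\mathcal{N}$ into a reflex one.

Cutting $S$ open along $\mathcal{N}$ turns a convex face $\Phi$ into a compact surface with corners
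$\bar{\Phi}$. We call the components of $\partial\bar{\Phi}$ the \emph{boundary curves} of $\Phi$.

\begin{prop}\label{face}
Every boundary curve of a convex face which is essential in $S$ is freely homotopic to a closed
path. These paths can be chosen simple, not crossed by any segment of the net, and such that any two
of them are disjoint or equal.
\end{prop}
\begin{proof}
Let $\Phi$ be a convex face with an essential boundary curve. Attach open collars to $\bar{\Phi}$ to
get a surface $S'$ with a local diffeomorphism to $S$, and pull back the metric and the path
geometry. In a small disc around any of its points, $\bar{\Phi}$ is the whole disc, a half cut off by
a chord, or the intersection of two such halves. By compactness $\bar{\Phi}$ is $\varepsilon$-convex in
$S'$ for some $\varepsilon$, so it is a carrier. Push the boundary curves into the collars and apply
Lemma \ref{zorn} and Proposition \ref{front}. We get disjoint simple closed paths in $\bar{\Phi}$ in
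the required classes.

A path in $\bar{\Phi}$ which touches the boundary must run along it. So each of these closed paths
lies in $\Phi$, or is a boundary curve all of whose angles equal $\pi$. In the second case no segment
of the net crosses its image in $S$, since such a segment would enter $\Phi$. The remaining
assertions follow, because paths that meet without crossing agree.
\end{proof}

The next lemma removes reflex points. Note that if $v$ is a reflex point, the continuation beyond
$v$ of any edge ending at $v$ enters the reflex sector.

\begin{lem}\label{prolong}
Let $\Phi$ be a relatively compact face of a net $\mathcal{N}$ with a reflex sector at $v$. Let $r$ be
the infinite path starting at $v$ which continues an edge ending at $v$, and let $W$ be a
neighbourhood of the closure of $r$. Then one can add finitely many segments, contained in $W$ and in
the closure of $\Phi$, to get a net $\mathcal{N}'$ whose reflex points are reflex points of
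$\mathcal{N}$ other than $v$. If $\mathcal{N}$ has at most two reflex points, then
$\dim H_1(\mathcal{N}',\mathcal{N};\mathbb{Z}/2)\leq4$.
\end{lem}
\begin{proof}
If $r$ runs into $\mathcal{N}$ or into itself, add it up to the first time this happens. The relative
homology has dimension $1$.

Otherwise $r$ is embedded and stays in $\Phi$. The $\omega$-limit set of its tangent vectors is
compact, so it contains a minimal set of the flow. Let $\delta$ be the path given by an orbit in this
minimal set. Since $\delta$ is approximated by late parts of $r$, it crosses neither itself nor any
segment in $\mathcal{N}\cup r$.

Suppose that $\delta$ is not closed. Then it is not contained in $\mathcal{N}$. Choose a short segment
$I\subset\Phi\cap W$ crossing $\delta$, and let $x_1,x_2,\ldots$ be the successive points where $r$
meets $I$. As $\delta$ is recurrent, it crosses $I$ at infinitely many points, and each is a limit of
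points $x_n$. A sequence in which every term is a new maximum or minimum has at most two limit points.
So some $x_n$ lies between two earlier terms. Let $x_i,x_j$ be its nearest earlier neighbours on the
two sides. Add $r$ up to $x_n$, and add $[x_i,x_j]\subset I$. Each of $x_i,x_j,x_n$ is an interior
point of a segment in the new net, and the relative homology has dimension $2$.

Suppose that $\delta$ is closed. Then it is simple and disjoint from $r$. Choose a short segment
$I\subset W$ which crosses $\delta$ at a point $z$ and meets $\mathcal{N}\cup\delta$ only there. The
points where $r$ meets $I$ accumulate at $z$ from at least one side. On this side let $x$ be one that is
closer to $z$ than all earlier ones, and let $x'$ be the first later one between $x$ and $z$. Add
$\delta$, the segment $[x,z]$, and $r$ up to $x'$. Again no new reflex point appears.

In this last case the relative homology has dimension $2$ plus the number of components of
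$\delta-\mathcal{N}$. Near a point of $\mathcal{N}$, the path $\delta$ is a limit of segments that miss
$\mathcal{N}$, so it lies in one closed sector. If this sector is not reflex, then $\delta$ runs along
its boundary. Hence the components of $\delta-\mathcal{N}$ can end only at reflex points. With at most
two reflex points there are at most two components.
\end{proof}

\section{Proof of the main theorem, Part 1}\label{partone}
Let $H$, $N$ and $P$ be as in Section \ref{review}.

\begin{defi}\em
A closed geodesic is \emph{realized} if some nonzero multiple of it is freely homotopic to a closed
path. A \emph{path core} of $N$ is a compact subsurface $\Omega\subset N$, bounded by disjoint simple
closed paths, whose inclusion is a homotopy equivalence.
\end{defi}

Homotopies lift, so a closed geodesic in $N$ is realized if and only if its image in $M$ is. If $N$ is
closed, it is its own path core. The following proposition already gives a closed path in $M$.

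\begin{prop}\label{onepath}
A path core $\Omega$ contains a closed path that is neither null-homotopic nor peripheral.
\end{prop}
\begin{proof}
As $\chi(\Omega)<0$, we may pass to a finite cover and assume that $\Omega$ has genus $h\geq5$. Let
$\hat{\Omega}$ be the closed surface obtained by capping off the boundary with discs. For a net
$\mathcal{N}\subset\Omega$ let $\nu(\mathcal{N})$ be the rank of
\[H_1(\mathcal{N};\mathbb{Z}/2)\to H_1(\hat{\Omega};\mathbb{Z}/2).\]
Choose segments $e_1,\ldots,e_m$ in the interior of $\Omega$ whose union has $\nu=2h$. We start with the
net $\partial\Omega$, which has $\nu=0$, and enlarge it in steps until it contains all the $e_i$. After
each step there will be no reflex points.

Take the $e_i$ in turn. If an end of $e_i$ is not on the current net $\mathcal{N}$, add the closure of
the component of $e_i-\mathcal{N}$ containing it. This does not change $\nu$ and creates at most two
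reflex points. Remove them by Lemma \ref{prolong}, which raises $\nu$ by at most $8$. After at most two
such steps both ends of $e_i$ are on the net. Then add the finitely many remaining components of
$e_i-\mathcal{N}$ one at a time. Each of these steps creates no reflex point and raises $\nu$ by at
most $1$.

The first net in this sequence with $\nu>0$ satisfies $0<\nu\leq8<2h$. Let $R$ be a regular neighbourhood
in $\hat{\Omega}$ of this net together with the caps. Suppose that every component of $\partial R$
bounded a disc in $\hat{\Omega}$. The complement of these discs would be connected and would carry
$H_1(\hat{\Omega};\mathbb{Z}/2)$. It would lie in $R$ or be disjoint from $R$, giving $\nu=2h$ or $\nu=0$.
So some component of $\partial R$ is essential in $\hat{\Omega}$. It is parallel to a boundary curve of
a face inside $\Omega$, and this face is convex. Proposition \ref{face} gives a closed path in $\Omega$
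that is essential in $\hat{\Omega}$, as required.
\end{proof}

Next we construct path cores. The difficulty is that closed paths may intersect much more than their
homotopy classes require.

\begin{prop}\label{core}
Suppose that one of the following holds.
\begin{enumerate}
\item $P$ is filled by realized geodesics.
\item Every boundary curve of $P$ is realized.
\end{enumerate}
Then $N$ has a path core $\Omega$. In case {\rm(1)} it can be chosen to contain in its interior given
closed paths representing multiples of the filling geodesics.
\end{prop}
\begin{proof}
We may assume $\partial P\neq\emptyset$. Let $\Gamma\subset N$ be a union of closed paths, one for each
of the geodesics in the hypothesis. It is a net without reflex points. A lift of one of these paths to
$\mathbb{H}^2$ has the same ideal endpoints as the corresponding geodesic. Therefore any two different
gaps are separated by such a lift. This is clear in case (2), and follows from (F2) in case (1).

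Let $Q\subset N$ be a closed metric neighbourhood of $P$ containing $\Gamma$ in its interior. Let
$\partial_j Q$ be a boundary curve, and let $U_j$ be the component of $Q-\Gamma$ containing it. By the
separation property, $U_j$ contains no other boundary curve of $Q$, and the image of $\pi_1(U_j)$ in
$H$ is the cyclic group of $\partial_jQ$. So $U_j$ embeds in the annular cover belonging to this group.
Cut open along $\Gamma$, it is a compact surface with one boundary curve essential in that annulus.
It must have a second one, $b_j$. The curve $b_j$ comes from $\Gamma$ and is homotopic to $\partial_jQ$.

By Theorem \ref{lerf}, $Q$ embeds in a finite cover $M'$ of $M$. All faces of the image of $\Gamma$ in
$M'$ are convex, since $M'$ is compact, and each $b_j$ is an essential boundary curve of one of them.
Proposition \ref{face} gives simple closed paths $c_j\subset M'$ homotopic to $b_j$. They are pairwise
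disjoint or equal, and the image of $\Gamma$ does not cross them.

Lift the homotopies to $N$. We get simple closed paths in $N$, one homotopic to each $\partial_jQ$,
which $\Gamma$ does not cross. They are pairwise disjoint, since no two of them are homotopic in $N$.
Each cuts off an annular end of $N$, and what remains is a path core $\Omega$. In case (1) the closed
paths in $\Gamma$ are essential and not peripheral. So they cannot lie in the closure of an annular end,
and hence lie in the interior of $\Omega$.
\end{proof}

\section{Proof of the main theorem, Part 2}\label{parttwo}
We now show that a filling family of closed paths forces all the others.

\begin{prop}\label{allcl}
Suppose that $P$ is filled by realized geodesics, and let $g\in H$ be primitive and not peripheral. Then
$g$ is represented by a closed path which is simple in the annulus $\langle g\rangle\backslash\mathbb{H}^2$.
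\end{prop}
\begin{proof}
Take $\Omega$ and $\Gamma$ as in case (1) of Proposition \ref{core}, with preimages $\tilde{\Omega}$ and
$\tilde{\Gamma}$ in $\mathbb{H}^2$. We call the lifts of the closed paths in $\Gamma$ \emph{strands}. They
lie within a uniform distance of their axes, and two strands cross if their axes do. By (F1),
$\tilde{\Gamma}$ is connected. So $g$ is represented by a loop in $\Gamma$. It lifts to a loop $a$ in the
annulus and to a $g$-invariant curve $\tilde{a}\subset\tilde{\Gamma}$ with ideal endpoints $g^\pm$. We will
enclose $a$ in a convex face.

We first observe:
\begin{enumerate}
\item[$(*)$] An infinite path in $\Omega$ that never meets $\Gamma$ has closure disjoint from $\Gamma$.
\end{enumerate}
Indeed, by (F2) each closed path in $\Gamma$ crosses $\Gamma$ transversely somewhere. Hence so does every
complete path meeting $\Gamma$, and so does every path that follows it closely for long enough.

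For each $\xi\in\Lambda-\{g^\pm\}$ we construct a \emph{barrier}. This will be a finite union of strands
and segments in $\tilde{\Omega}$, lying in an arbitrarily small neighbourhood of $\xi$ in the closed disc
$\mathbb{H}^2\cup\partial\mathbb{H}^2$. It will separate $\tilde{a}$, within $\tilde{\Omega}$, from a smaller
neighbourhood of $\xi$.

Suppose that $\xi$ is not an endpoint of a gap. Take a geodesic ray in $\tilde{P}$ tending to $\xi$. The
tangent vectors of its projection to $P$ have a limit not tangent to $\partial P$, for otherwise the ray
would be asymptotic to a boundary line. By (F2) the ray crosses axes at arbitrarily late times, at angles
bounded away from zero. These axes converge to $\xi$ and separate it from the origin of the ray. One of the
corresponding strands is a barrier.

Suppose that $\xi$ is an endpoint of a gap. Let $\beta$ be the component of $\partial\tilde{\Omega}$ facing
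this gap, and let $t$ be the generator of its stabilizer with attracting fixed point $\xi$. Choose a polygonal
arc $e$ in $\tilde{\Omega}$, made of segments, from $\beta$ to $\tilde{\Gamma}$. We take it disjoint from
$\tilde{\Gamma}\cup\partial\tilde{\Omega}$ except at its ends. At each inner vertex of $e$ consider the
continuation of the arriving edge. If it reaches $\tilde{\Gamma}\cup\partial\tilde{\Omega}$, add it to $e$ up to
that point. If it never does, add nothing and call the vertex \emph{open}. Finally, add a strand through each
point where $e$ or an added segment ends on $\tilde{\Gamma}$. Call the result $Y$.

The arc $e$ and the strand at its end separate the two ends of $\beta$ within $\tilde{\Omega}$. No strand shares
an ideal endpoint with $\beta$, so $t^nY$ converges to $\xi$ as $n\to\infty$. Thus $t^nY$ is a barrier for large
$n$. The only possible reflex points of $Y\cup\partial\tilde{\Omega}$ are the open vertices.

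Choose all barriers disjoint from $\tilde{a}$ and bounded away from $g^\pm$. The group $\langle g\rangle$ acts
properly and cocompactly on $\tilde{\Omega}\cup\Lambda-\{g^\pm\}$. So the $\langle g\rangle$-translates of
finitely many of the smaller neighbourhoods cover $\Lambda-\{g^\pm\}$. The corresponding barriers and
$\partial\tilde{\Omega}$ project to a net in the annulus. This net is disjoint from $a$, and the face containing
$a$ is relatively compact.

The net has finitely many reflex points, all of them open vertices. At each of them there is an edge whose
continuation never meets the preimage of $\Gamma$. By $(*)$ the closure of this continuation misses $a$. So we can
apply Lemma \ref{prolong} with $W$ disjoint from $a$. After finitely many applications the face containing $a$ is
convex. It contains an essential loop of the annulus, so it has an essential boundary curve. Proposition
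\ref{face} gives a simple closed path representing $g$ or $g^{-1}$, and we reverse it if necessary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{itheo}(1)]
Apply Lemma \ref{span} to the set of realized geodesics in $M$, and let $\sigma$ be the resulting multicurve. Every
filled piece has a path core by Proposition \ref{core}(1), so its boundary curves are realized. By Lemma
\ref{span}(3), all curves of $\sigma$ are realized. By Proposition \ref{core}(2), every piece then has a path core,
and by Proposition \ref{onepath} it has a realized geodesic in its interior. So all pieces are filled by realized
geodesics.

Consider a nontrivial class containing a loop disjoint from $\sigma$. It is a power of a primitive element $g$ of the
fundamental group of some piece. If $g$ is peripheral, it is represented by a boundary curve of the path core.
Otherwise it is represented by a closed path by Proposition \ref{allcl}. Running through this path several times
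represents the given class.

Conversely, if a nontrivial class contains a closed path, its geodesic is realized and does not cross $\sigma$. So the
class contains a loop disjoint from $\sigma$.

Finally, $\sigma$ consists exactly of the simple closed geodesics that cross no geodesic in the complement of $\sigma$
and no curve of $\sigma$. So it is determined by the set of classes containing a closed path.
\end{proof}

\section{Growth of closed paths}\label{growth}
To control lengths we need carriers with a fixed $\varepsilon$. We get them by working in a subgroup that avoids $\sigma$.

\begin{proof}[Proof of Theorem \ref{itheo}(2)]
Let $P$ be a piece and choose a filling family in $P$. By Proposition \ref{allcl} we can represent its members by closed
paths whose lifts to $\mathbb{H}^2$, the strands, are embedded lines. Take a finite cover of $P$ of genus at least two,
and in its interior a one-holed torus $F$ with geodesic boundary. Let $H'=\pi_1(F)\leq G$, and let
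$\tilde{F}\subset\tilde{P}$ be the convex hull of its limit set. By part (1), $\partial F$ is realized. So by Proposition
\ref{core}, $H'\backslash\mathbb{H}^2$ has a path core $\Omega$, with preimage $\tilde{\Omega}$.

We fix some constants. The strands are properly embedded and periodic, and they fall into finitely many orbits. So there
is an $\varepsilon>0$ for which $\tilde{\Omega}$ and both closed sides of every strand are $\varepsilon$-convex. The
surfaces $\Omega$ and $F$ are compact cores of the same cover. Hence there is a $D$ such that
\begin{enumerate}
\item each strand lies within distance $D$ of its axis, and $\tilde{\Omega}$ lies within distance $D$ of $\tilde{F}$;
\item for every $g\in H'-\{1\}$ there is a connected $g$-invariant curve $\tilde{a}\subset\tilde{\Omega}$ within distance
$D$ of the translation axis $\alpha$ of $g$.
\end{enumerate}
No complete geodesic in $\tilde{F}$ is a boundary line of $\tilde{P}$. By (F2) and compactness of $F$, there are
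$L,\theta>0$ such that every geodesic arc of length $L$ in $\tilde{F}$ crosses an axis of the family at an angle of at least
$\theta$.

Let $g\in H'$ be primitive, with translation length $\ell(g)$. For every strand whose axis is at distance more than $2D$ from
$\alpha$, take the closed side containing $\tilde{a}$. Intersect all these sides with $\tilde{\Omega}$, and let $\tilde{K}$ be the
component containing $\tilde{a}$. It is $g$-invariant, $\varepsilon$-convex and arcwise connected.

We claim that $\tilde{K}$ lies within a distance $R$ of $\alpha$, with $R$ independent of $g$. Let $x\in\tilde{\Omega}$ be far from
$\alpha$. Drop the perpendicular to $\alpha$ from a point of $\tilde{F}$ within distance $D$ of $x$. It lies in $\tilde{F}$, so within
distance $L$ of its midpoint it crosses an axis at an angle of at least $\theta$. The orthogonal projection of this axis to the line of
the perpendicular has length bounded in terms of $\theta$. So if $d(x,\alpha)$ exceeds a constant depending only on $D,L,\theta$, this
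axis separates $x$ from $\alpha$ and is at distance more than $2D$ from both. Its strand then separates $x$ from $\tilde{a}$, and
$x\notin\tilde{K}$.

Therefore $\tilde{K}$ projects to a carrier in $\langle g\rangle\backslash\mathbb{H}^2$ which lies in the $R$-neighbourhood of the closed
geodesic. A minimal carrier inside it is covered by at most $C\ell(g)$ discs of radius $\varepsilon/3$ centred on it, with $C$ independent
of $g$. Apply Proposition \ref{front} to an essential simple closed curve far out in the annulus. We get a closed path representing $g$ of
length at most $C'\ell(g)$, with $C'$ independent of $g$.

The group $H'$ is free of rank two, so the number of its primitive conjugacy classes with $\ell(g)\leq T$ grows exponentially in $T$. The
number of these that give the same class in $G$ is at most the degree of the cover of $P$. This proves the estimate.
\end{proof}

\section{Connections vs.\ metrics}\label{examp}
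It remains to show that every multicurve occurs. Let $\nabla^0$ be a connection preserving a Riemannian metric, let $E$ be a vector field,
and put
\begin{equation}\label{thermo}
\nabla_XY=\nabla^0_XY-\langle X,Y\rangle E+\langle Y,E\rangle X.
\end{equation}
This connection also preserves the metric. The velocity $w$ of a unit speed geodesic of $\nabla$ satisfies
\[\nabla^0_ww=E-\langle w,E\rangle w.\]
If $\nabla^0$ is the Levi-Civita connection, this is the equation of a Gaussian thermostat; see Przytycki and Wojtkowski \cite{przwoj}.

\begin{prop}\label{trap}
For every multicurve $\sigma\subset M$ there is a linear connection such that a nontrivial class contains a closed geodesic if and only
if it contains a loop disjoint from $\sigma$.
\end{prop}
\begin{proof}
Choose a metric in which the curves of $\sigma$ have disjoint flat collars $\mathbb{R}/\mathbb{Z}\times[-1,1]$, with coordinates $(x,y)$.
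Choose a smooth function $f\geq0$ supported in $(-1,1)$ with $\int f>\pi$. Let $E=f(y)\,\partial_x$ on the collars and $E=0$ elsewhere.
Define $\nabla$ by (\ref{thermo}), using the Levi-Civita connection.

In a collar write $w=\sin\phi\,\partial_x+\cos\phi\,\partial_y$. The geodesic equation becomes
\[y'=\cos\phi,\qquad\phi'=f(y)\cos\phi.\]
So $\cos\phi$ either vanishes identically or keeps its sign while the geodesic is in the collar. In the second case $y$ is strictly monotone
and $d\phi/dy=f(y)$. Passing through the whole collar would then change $\phi$ by more than $\pi$, which is impossible. Hence a closed geodesic
that meets the open collar is a circle on which $y$ is constant. Every closed geodesic is therefore homotopic to a loop disjoint from $\sigma$.

Conversely, the complement of the open collars is a compact surface with geodesic boundary on which $\nabla$ is the Levi-Civita connection. A
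shortest loop in any nontrivial class of this surface is a closed geodesic.
\end{proof}

This completes the proof of Theorem \ref{itheo}. Scaling $E$ down to $0$ joins the connection to a Riemannian one, and along this family the
classes crossing $\sigma$ regain their closed geodesics.

The hypotheses of the theorem cannot simply be dropped. Without the symmetry of $\lambda$ we could take $\lambda=1$ on a hyperbolic surface. The
paths are then horocycles, and none of them is closed. The conditions on genus and dimension are needed because of the following.

\begin{prop}
The torus, and every closed manifold of dimension at least three with Euler characteristic zero, has a linear connection without closed geodesics.
\end{prop}
\begin{proof}
Such a manifold has a smooth nowhere zero vector field $E$ without closed orbits. On the torus take a linear field of irrational slope. In higher
dimensions such a field exists by Wilson \cite{wilson} and G.~and K.~Kuperberg \cite{kuperb}. Choose a metric in which $E$ has length one, and a
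metric connection $\nabla^0$ with $\nabla^0E=0$. Along a unit speed geodesic of (\ref{thermo}) we have
\[\frac{d}{dt}\langle w,E\rangle=1-\langle w,E\rangle^2.\]
A closed geodesic would therefore have $w=\pm E$, and would be a closed orbit of $E$.
\end{proof}

\begin{rema}\em
A shortest loop in a simple homotopy class of an oriented Riemannian surface is simple. The closed paths of Proposition \ref{allcl} are only shown to
be simple in an annular cover. We do not know whether every simple class disjoint from $\sigma$ contains a closed path that is simple in $M$ itself.
\end{rema}

\end{document}
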